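# The sharp integrability threshold for scalar curvature lower bounds under convergence in measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let smooth metrics $g_k$ on an $n$-manifold, $n\ge3$, converge in measure to a smooth metric $g$. We prove that scalar curvature lower bounds pass to the limit if $g_k$ and $g_k^{-1}$ are locally bounded in $L^p$ for some $p>\frac{(n-1)(n+2)}{2n}$. An example on a cube shows that this fails at the critical exponent. In particular, Gromov's question on bi-Lipschitz convergence in measure has a positive answer in every dimension $n\ge 3$.

## 1. Introduction

Gromov [G1] proved that scalar curvature lower bounds are preserved under $C^0$ convergence of smooth metrics to a smooth metric. Bamler [Ba] gave another proof. Gromov [G2, §3.1.3] asked whether convergence in measure suffices, in particular for uniformly bi-Lipschitz metrics. The best previous results known to me are the following.

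* On closed **three**-manifolds, Mazurowski and Yao [MY3, Theorem 4] proved that $R\ge0$ is preserved under uniformly bi-Lipschitz convergence in measure. They also showed that convergence in measure alone is not enough.
* In all dimensions $n\geq 3$, Lee [L], extending [MY1], proved preservation when the bi-Lipschitz constant is at most $1+\varepsilon(n)$.
* On closed three-manifolds, $R\ge 0$ is preserved if $g_k^{\pm1}\to g^{\pm1}$ in $L^P$ for a large $P>3$ and the entropy of $g_k$ is almost Euclidean [MY3, Theorem 6]. Question 9 of [MY3] asks whether $L^p$ convergence of $g_k^{\pm1}$ alone suffices, for a given $1\le p<\infty$.
* On closed three-manifolds, lower bounds are preserved under "volume above distance below" convergence, even for varying manifolds [MY2].

Throughout, $n\ge3$ and
$$p_n=\frac{(n-1)(n+2)}{2n}=\frac{n+1}2-\frac1n .$$
If $\mu_1^2\ge\dots\ge\mu_n^2$ are the eigenvalues of a metric $h$ relative to $g$, with $\mu_i>0$, put
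$$\mathcal D_\theta(h;g)=\max(1,\mu_n^{-\theta})\prod_{i=1}^n\max(\mu_i,\mu_i^{-1}).$$

**Theorem A.** *Let $M$ be any $n$-manifold without boundary, and let $\kappa$ be a continuous function on $M$. Let smooth metrics $g_k$ with $R_{g_k}\ge\kappa$ converge locally in measure to a smooth metric $g$. Assume that the functions $\mathcal D_\theta(g_k;g)$ are locally equi-integrable for some $\theta>1-\frac2n$. Then $R_g\ge\kappa$.*

*The equi-integrability assumption holds in each of the following cases.*

*(a) $g_k$ and $g_k^{-1}$ are bounded in $L^p_{\rm loc}$ for some $p\in(p_n,\infty]$.*

*(b) $g_k\ge cg$ for a constant $c>0$, and $\operatorname{Vol}(M,g_k)\to\operatorname{Vol}(M,g)<\infty$.*

For (a), choose $1-\frac2n<\theta<2p-n$ and use $\mathcal D_\theta\le\max(\mu_1,\mu_n^{-1})^{n+\theta}$. For (b), we have $\mathcal D_\theta\le C\prod\mu_i$, and $\prod\mu_i\to1$ in $L^1$ by Scheffé's lemma.

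**Theorem B.** *On the $n$-dimensional cube there are smooth metrics $g_k,g$ with $R_{g_k}>0$ and $R_g<0$ everywhere, such that $g_k\to g$ and $g_k^{-1}\to g^{-1}$ in $L^{p_n}$.*

The case $p=\infty$ of (a) extends the main theorem of [MY3] to all dimensions $n\geq3$, all lower bounds, and manifolds that need not be compact, complete or spin. In dimension three, (a) removes the entropy assumption from [MY3, Theorem 6] and allows every $p>5/3$.

Case (b) covers volume above distance below convergence on a fixed manifold in every dimension $n\geq 3$. Indeed, $g_k\ge g$ and volume convergence imply convergence in measure.

Together the theorems answer Question 9 of [MY3] as follows: *$L^p_{\rm loc}$ convergence of metrics and their inverses preserves $R\ge0$ on all $n$-manifolds if and only if $p>p_n$.* The examples in Theorem B are incomplete. I do not determine whether a smaller exponent suffices on closed manifolds.

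**Method.** We use the Bott–Dirac operator on $\mathbb R^n$, which Wang, Xie and Yu [WXY] applied to Gromov's cube inequality. See also [CZ] for Dirac operators with potentials in scalar curvature geometry. The difficulty is that a zero mode may concentrate where $g_k$ is far from $g$. We prevent this by letting the potential grow like $|\psi|^{2/\theta}$, and we solve the resulting nonlinear equation by the Borsuk–Ulam theorem. The Lichnerowicz formula remains coercive for $\theta>1-\frac2n$, and this produces $p_n$.

**Notation.** On $\mathbb R^n$, the metric $g_E$, the balls $B_r=B_r(0)$, and norms without subscripts are Euclidean. Integrals with no indicated measure are Lebesgue integrals. $\mathcal M$ is the centred Hardy–Littlewood maximal operator. Since $\mathcal D_\theta$ is nondecreasing in $\theta$, we may fix $1-\frac2n<\theta<1$.

## 2. A nonlinear Dirac equation

Let $h$ be a smooth metric on $\mathbb R^n$ that is Euclidean outside a compact set. Take the $\mu_i$ relative to $g_E$, and set $V=\max(1,\mu_n^{-1})$ and $m=\mathcal D_\theta(h;g_E)\geq1$. For covectors $\xi$, the definitions give
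$$|\xi|_h\le V|\xi|,\qquad |\xi|^2\le m\,|\xi|_h^2\sqrt{\det h},\qquad V^{2+\theta}\sqrt{\det h}\le m. \tag{1}$$

On $\Lambda^*\mathbb R^n$ let $c_i=dx^i\wedge{}-\iota_{\partial_i}$ and $\hat c_i=dx^i\wedge{}+\iota_{\partial_i}$. These $2n$ operators anticommute pairwise and exchange even and odd forms. The $c_i$ are skew with square $-1$, and the $\hat c_i$ are symmetric with square $1$.

Use the orthonormal frame $e_i=h^{-1/2}\partial_i$ to define $c(e_i)=c_i$, and write $\hat c(f)=\sum f^i\hat c_i$ for $f\in\mathbb R^n$. On $\Lambda^*\mathbb R^n$-valued functions put
$$\nabla=d+\tfrac14\sum_{i,j}h(\nabla^h e_i,e_j)c_ic_j,\qquad D=\sum_i c_i\nabla_{e_i}.$$
After complexification, $D$ is a sum of copies of the spin Dirac operator. The $\hat c_i$ are parallel, and the Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14R_h$ holds.

For a linear map $A:(T_x\mathbb R^n,h)\to\mathbb R^n$, let $\|A\|_h$ be the sum of its singular values. By the singular value decomposition, $\sum_i c_i\hat c(Ae_i)$ has operator norm at most $\|A\|_h$.

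Let $\mathcal H=\{\psi\in H^1:|x|\psi\in L^2\}$. Let $\mathcal S$ be the unit sphere in the space of even-degree sections in $L^2(dv_h)$.

**Lemma 1.** *Let $\lambda'>0$. Let $q:\mathcal S\to L^\infty(\mathbb R^n;\mathbb R^n)$ have bounded image and satisfy $q[-\psi]=q[\psi]$. Assume that $q[\psi_j]\to q[\psi]$ a.e. whenever $\psi_j\to\psi$ in $L^2$ and a.e. Then some $\psi\in\mathcal S\cap\mathcal H$ solves*
$$D\psi+\hat c(\lambda'x+q[\psi])\psi=0.$$

*Proof.* Put $B=D+\hat c(\lambda'x)$. Then $B^2$ differs from $\nabla^*\nabla+\lambda'^2|x|^2$ by a bounded term. So $B$ is self-adjoint with domain $\mathcal H$ and has compact resolvent.

The index of $B$, from even to odd sections, is constant along the segment from $h$ to $g_E$. For $g_E$ we have $B^2=-\Delta+\lambda'^2|x|^2+\lambda'(2j-n)$ on $j$-forms. The kernel is spanned by the $0$-form $e^{-\lambda'|x|^2/2}$, so the index is $1$.

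Let $E_j^+$ and $E_j^-$ be spanned by the even and odd eigensections of $B^2$ with eigenvalue at most $j$. Then $\dim E_j^+=\dim E_j^-+1$. Let $\Pi_j$ be the orthogonal projection onto $E_j^-$.

The map $\mathcal N(\psi)=\hat c(q[\psi])\psi$ from $\mathcal S$ to $L^2$ is odd and bounded. It is continuous by dominated convergence along subsequences. By the Borsuk–Ulam theorem, the map $B+\Pi_j\mathcal N:\mathcal S\cap E_j^+\to E_j^-$ has a zero $\psi_j$. Since $B\psi_j$ is bounded in $L^2$, a subsequence converges weakly in $\mathcal H$ and strongly in $L^2$. The limit lies in $\mathcal S$ and solves $B\psi+\mathcal N(\psi)=0$. ∎

Write $\nu=x/|x|$.

**Lemma 2.** *There is $c_0=c_0(n,\theta)\in(0,1]$ with the following property. Let $f_0:\mathbb R^n\to\mathbb R^n$ be Lipschitz, with $f_0(x)$ a positive multiple of $x$. Let $w>0$ be locally Lipschitz on $\mathbb R^n\setminus\{0\}$, with $|x||d\log w|$ bounded, and let $\Lambda>0$. Suppose that $\psi\in\mathcal H$ solves*
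$$D\psi+\hat c(f_0+\varphi\nu)\psi=0,\qquad\text{where }\ u=|\psi|,\quad \varphi=\min(\Lambda,wu^{2/\theta}).\tag{2}$$
*Put $\tau=\varphi/(|f_0|+\varphi)$ and $\beta=1-\tau+c_0\tau\in[c_0,1]$. Then*
$$\int\big(\beta|du|_h^2+Pu^2\big)\,dv_h\le0,\tag{3}$$
*where*
$$P=\tfrac14R_h+|f_0|^2-\|df_0\|_h+|f_0|\varphi+c_0\varphi^2-V\varphi\Big(\frac n{|x|}+|d\log w|\Big).$$

*Proof.* Put $f=f_0+\varphi\nu$ and $F=f_0+\theta\varphi\nu$. Let $\sigma$ be the indicator function of $\{\varphi<\Lambda\}$. Almost everywhere on $\{u>0\}$,
$$d\varphi=\sigma\varphi\Big(d\log w+\frac2\theta\frac{du}u\Big).$$
Hence $u|d(\varphi\nu)|\le C(u/|x|+|du|)$, which is in $L^2$ by Hardy's inequality. It follows that $\hat c(F)\psi\in H^1_{\rm loc}$.

Pair the identity $D(\hat c(F)\psi)=-\hat c(F)D\psi+\sum c_i\hat c(e_iF)\psi$ with $\psi$ and integrate by parts. There is no term at infinity, because $|x|u\in L^2$. Using (2), we obtain
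$$\int\Big(2\langle f,F\rangle u^2+\sum_i\langle c_i\hat c(e_iF)\psi,\psi\rangle\Big)dv_h=0.\tag{4}$$
The Lichnerowicz formula gives
$$\int\big(|\nabla\psi|^2+\tfrac14R_hu^2-|D\psi|^2\big)dv_h=0.\tag{5}$$

We bound the sum of the two integrands from below. They vanish a.e. on $\{u=0\}$. At a point where $u>0$, rotate the frame so that $\operatorname{grad}_hu=ae_1$ with $a=|du|_h$. Put $b=\langle D\psi,c(e_1)\psi\rangle/u$, so that $|b|\le|D\psi|=|f|u$. We have
$$2\langle f,F\rangle u^2-|D\psi|^2=\big(1-\tau+(2\theta-1)\tau\big)|D\psi|^2 .$$
Since $\hat c(\nu)\psi=-D\psi/|f|$, the part of $dF$ containing $du$ contributes
$$\frac{2\sigma\varphi a}{u}\langle c(e_1)\hat c(\nu)\psi,\psi\rangle=2\sigma\tau ab .$$
Estimating the rest of $dF$ by its norm $\|\cdot\|_h$, we see that the sum of the integrands is at least
$$(1-\tau)\big(|\nabla\psi|^2+|D\psi|^2\big)+\tau Q+\Big(\tfrac14R_h-\|df_0\|_h-V\varphi\big(\tfrac n{|x|}+|d\log w|\big)\Big)u^2,\tag{6}$$
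where $Q=|\nabla\psi|^2+(2\theta-1)|D\psi|^2+2\sigma ab$.

We estimate $Q$ as in the refined Kato inequality. The spinors $T_i=\nabla_{e_i}\psi+\frac1nc(e_i)D\psi$ satisfy $\sum c(e_i)T_i=0$. Thus $|T_1|^2\le(n-1)\sum_{i>1}|T_i|^2$, and
$$|\nabla\psi|^2=\sum_i|T_i|^2+\tfrac1n|D\psi|^2\ge\tfrac n{n-1}t^2+\tfrac1n|D\psi|^2,\qquad t:=\langle T_1,\psi/u\rangle=a-\tfrac bn .$$
Put $\gamma=2\theta-1+\frac1n$. Our assumption on $\theta$ says that $\gamma>1-\frac3n\ge0$. We get
$$Q\ge\tfrac n{n-1}t^2+2\sigma tb+\big(\gamma+\tfrac{2\sigma}n\big)b^2+\gamma\big(|D\psi|^2-b^2\big).$$
The quadratic form in $(t,b)$ given by the first three terms is positive definite. For $\sigma=0$ this is clear, and for $\sigma=1$ it follows from $\frac n{n-1}(\gamma+\frac2n)>1$. Hence $Q\ge c_0(a^2+|D\psi|^2)$ for some $c_0\in(0,1]$.

Since also $|\nabla\psi|\ge a$, the first two terms of (6) total at least $\beta(a^2+|f|^2u^2)$. Finally,
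$$\beta|f|^2=(|f_0|+c_0\varphi)(|f_0|+\varphi)\ge|f_0|^2+|f_0|\varphi+c_0\varphi^2 .$$
Adding (4) and (5) proves (3). ∎

## 3. A Sobolev inequality on a good set

Keep $h$ and $m$ as above. The next proof combines Hedberg's argument with Maz'ya's truncation.

**Lemma 3.** *Suppose $\mathcal Mm\le A$ on a measurable set $G$. Let $W\ge0$ satisfy $\int_FW\le\alpha|F|^{1-2/n}$ for all measurable $F\subset G$. Then every nonnegative $u\in H^1(\mathbb R^n)$ satisfies*
$$\int_GWu^2\,dx\le C(n,A)\,\alpha\int_{\mathbb R^n}|du|_h^2\,dv_h .$$

*Proof.* For $v\in H^1$ put $e=|dv|_h^2\sqrt{\det h}$. By (1), $|dv|\le\sqrt{me}$. For a.e. $x\in G$, the Riesz potential bound and the Cauchy–Schwarz inequality give
$$|v(x)|\le C\int_0^\infty\rho^{-n}\int_{B_\rho(x)}|dv|\,d\rho\le C\int_0^\infty\min\big(\mathcal Me(x),\rho^{-n}\|e\|_1\big)^{1/2}d\rho .$$
As $n>2$, the right side is at most $C\,\mathcal Me(x)^{\frac12-\frac1n}\|e\|_1^{1/n}$. The weak $(1,1)$ inequality for $\mathcal M$ yields
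$$s^2\,|G\cap\{|v|\ge s\}|^{1-2/n}\le C\|e\|_1\qquad(s>0).$$
Apply this to $v_j=\min((u-2^{j-1})_+,2^{j-1})$ with $s=2^{j-1}$, for $j\in\mathbb Z$. The energies of the $v_j$ sum to that of $u$. Therefore
$$\int_GWu^2\le\alpha\sum_j4^{j+1}|G\cap\{u\ge2^j\}|^{1-2/n}\le C\alpha\int|du|_h^2\,dv_h.\qquad∎$$

## 4. Proof of Theorem A

Suppose $R_g(o)<\kappa(o)$ at some point $o$. Choose constants $\kappa_0$ and $\delta\in(0,1)$ such that $\kappa\ge\kappa_0$ near $o$ and $\kappa_0-R_g(o)\ge4(n+2)\delta$. Work in $g$-normal coordinates at $o$. Take $r$ so small that $\kappa\ge\kappa_0$ and $\frac12g_E\le g\le2g_E$ on $B_{5r}$.

### Step 1. An inequality for the limit metric

Put
$$U_\lambda=\tfrac14\kappa_0+\lambda^2|x|^2-\lambda\operatorname{tr}(g^{-1/2}).$$
We claim that, after decreasing $r$, for every large $\lambda$ there is a smooth vector field $X$ with compact support in $B_r$ such that
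$$U_\lambda+\operatorname{div}_gX-|X|_g^2\ge\delta\quad\text{on }B_r.\tag{7}$$

With $\mathrm{Ric}=\mathrm{Ric}_g(o)$, we have $g_{ij}x^j=x^i$ and
$$\operatorname{tr}(g^{-1/2})=n+\tfrac16\mathrm{Ric}(x,x)+O(|x|^3),\qquad \operatorname{div}_gx=n-\tfrac13\mathrm{Ric}(x,x)+O(|x|^3).$$
For $X_0=(\lambda-\delta)x-\frac14\mathrm{Ric}\cdot x$, the terms in $\lambda\,\mathrm{Ric}(x,x)$ cancel, and
$$U_\lambda+\operatorname{div}_gX_0-|X_0|_g^2=\tfrac14(\kappa_0-R_g(o))-n\delta+2\delta\lambda|x|^2+O(\lambda|x|^3+|x|^2).$$
For $r$ small, independently of $\lambda$, this is at least $\delta+\delta\lambda|x|^2$ on $B_r$.

Let $X=(1-\zeta^2)X_0$, where $0\le\zeta\le1$ is smooth, vanishes on $B_{r/2}$, and equals $1$ outside $B_{3r/4}$. For large $\lambda$, replacing $X_0$ by $X$ changes the left side by at least $c\lambda^2\zeta^2-C\lambda\zeta\ge-C'$, with constants independent of $\lambda$. The change occurs only where $|x|\ge r/2$, so $\delta\lambda|x|^2$ absorbs it. This proves (7). From now on $r$ is fixed.

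### Step 2. Good and bad sets

Choose a cutoff $0\le\chi\le1$ supported in $B_{4r}$ and equal to $1$ on $B_{3r}$. Replace $g_k$ by $\chi g_k+(1-\chi)g_E$, and do the same for $g$. These are metrics on $\mathbb R^n$, and still $g_k\to g$ in measure.

Changing the reference metric from $g$ to $g_E$ changes $\mathcal D_\theta$ by a bounded factor, and the interpolation moves each eigenvalue towards $1$. Thus $m_k=\mathcal D_\theta(g_k;g_E)$ is equi-integrable on $B_{4r}$. So there are $\varepsilon_k\to0$ such that, for large $k$, the compact sets $E_k=\{|g_k-g|\ge\varepsilon_k\}$ satisfy $\int_{E_k}m_k\le\varepsilon_k^2$. Off $E_k$ we have $\frac14g_E\le g_k\le4g_E$ and $m_k\le C$. Put
$$Z_k=E_k\cup\{\mathcal M(m_k1_{E_k})>1\},\qquad G_k=\mathbb R^n\setminus Z_k .$$
Then $\mathcal Mm_k\le C$ on $G_k$. By the weak $(1,1)$ inequality, $\int_{Z_k}m_k\le C\varepsilon_k^2$.

By the same inequality, $Z_k\cup\{\mathcal M(m_k1_{Z_k})>\varepsilon_k\}$ has measure at most $C\varepsilon_k$. Choose points $y_k\to0$ outside this set.

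The point $y_k$ is interior to $G_k$. Indeed, if $|x-y_k|<\frac12\operatorname{dist}(y_k,E_k)$, then any ball $B_\rho(x)$ meeting $E_k$ lies in $B_{2\rho}(y_k)$. Hence $\mathcal M(m_k1_{E_k})(x)\le2^n\varepsilon_k<1$.

Put $h=g_k(\cdot+y_k)$, $G=G_k-y_k$, $Z=Z_k-y_k$ and $\varepsilon=\varepsilon_k$. Define $m,V$ from $h$ as in §2. With $o(1)$ referring to $k\to\infty$, we have:

* $R_h\ge\kappa_0$ on $B_{2r}$;
* on $G$, $\frac14g_E\le h\le4g_E$, $\mathcal Mm\le C$, and $|h-g|=o(1)$ uniformly;
* $0\notin\overline Z$ and $\int_Zm=o(1)$.

Moreover $\int_{Z\cap B_\rho}m\le\varepsilon|B_\rho|$ for all $\rho>0$. By the layer-cake formula,
$$\int_ZmH\le\varepsilon\int_{\mathbb R^n}H\quad\text{for every radial nonincreasing }H\ge0.\tag{8}$$

### Step 3. The potential

The parameters $\lambda$, $\eta_0\in(0,1)$ and $\Lambda$ will be fixed in this step. Put
$$K=\varepsilon^{-1/2},\qquad\eta=\max\big(\eta_0,\min(1,2-|x|/r)\big),\qquad f_0=\lambda x/\eta .$$
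For any $u\ge0$ with $\int u^2dv_h=1$, define on $\mathbb R^n\setminus\{0\}$
$$S(x)=K\Big((1+|x|)^{-n}+\int_G\frac{u(z)^2\,dz}{(|x|+|z|)^n}\Big),$$
$$w=\frac{(\eta^{2+\theta}S)^{-1/\theta}}{|x|},\qquad W=\frac{\min(1,u^2/S)}{|x|^2}.$$
Let $\varphi,\tau,P$ be given by the formulas of Lemma 2. The function $S$ is positive, radial and decreasing, with $|d\log S|\le n/|x|$. Hence, for some $C_1=C_1(n,\theta)$,
$$\|df_0\|_h\le\frac{C_1\lambda V}{\eta^2},\qquad\frac n{|x|}+|d\log w|\le\frac{C_1}{\eta|x|}.\tag{9}$$
For $|x|>2r$ the function $\eta$ equals the constant $\eta_0$, and both bounds improve by a factor $\eta_0$.

We bound $P$ almost everywhere in four regions. None of the choices of parameters depends on $u$.

*(i) On $G\cap(B_{2r}\setminus B_r)$.* Here $V\le2$, so
$$P\ge\tfrac14\kappa_0+\eta^{-2}(\lambda^2r^2-2C_1\lambda)+\eta^{-1}\varphi(\lambda r-2C_1/r).$$
Fix $\lambda$, independent of $k$, so large that $P\ge1$ here and (7) holds. Fix the corresponding $X$. Constants below may depend on $r$ and $\lambda$, but not on $k,u,\eta_0,\Lambda$.

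*(ii) Outside $B_{2r}$.* Here
$$P\ge\tfrac14R_h+\frac{4\lambda^2r^2}{\eta_0^2}-\frac{C_1\lambda V}{\eta_0}+\varphi\Big(\frac{2\lambda r}{\eta_0}-\frac{C_1V}{2r}\Big).$$
For each $k$, the functions $R_h$ and $V$ are bounded. Fix $\eta_0=\eta_0(k)$ so small that $P\ge1$ here.

*(iii) On $Z\cap B_{2r}$.* Put $Y=V/(\eta|x|)\ge1/(2r)$. By (9), there is a constant $L$ such that
$$P-1\ge c_0\varphi^2-CY\varphi-CY^2\ge\tfrac12c_0(\varphi^2-L^2Y^2).$$
Since $0\notin\overline Z$, we can fix $\Lambda=\Lambda(k)$ with $\Lambda>LY$ throughout this region. Where $\varphi\ge LY$, we have $P\ge1$. Where $\varphi<LY$, we have $\varphi=wu^{2/\theta}$, and so
$$u^2=\eta^{2+\theta}S\,(|x|\varphi)^\theta\le L^\theta\eta^2V^\theta S.$$
In both cases
$$Pu^2\ge u^2-CV^{2+\theta}S|x|^{-2}.\tag{10}$$

*(iv) On $\Omega:=G\cap B_r$.* Here $\eta=1$, $V\le2$ and $\|df_0\|_h=\lambda\operatorname{tr}(h^{-1/2})$. Also $|x|\varphi\le(u^2/S)^{1/\theta}$. As $\theta<1$, this gives $\min(1,|x|\varphi)\le|x|^2W$. Therefore
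$$P\ge U_\lambda-o(1)+c_0\varphi^2-C\varphi/|x|\ge U_\lambda-o(1)-CW,\tag{11}$$
$$\tau\le\min\big(1,\varphi/(\lambda|x|)\big)\le CW.\tag{12}$$

Now apply Lemma 1 with $\lambda'=\lambda/\eta_0$ and $q[\psi]=f_0-\lambda'x+\varphi\nu$, where $\varphi$ is formed from $u=|\psi|$. This map is even and has bounded image. It has the required continuity, because $L^2$ convergence of $u$ implies pointwise convergence of $S$ off the origin. We obtain a solution of (2). From now on $u$ is its length, so $\int u^2dv_h=1$ and (3) holds.

### Step 4. The errors are small

Put $\mathcal E=1+\int|du|_h^2\,dv_h$. By scaling, $\int(|x|+|z|)^{-n}|x|^{-2}dx=C|z|^{-2}$. Lemma 3 applies to the weight $|z|^{-2}$, so
$$\int S|x|^{-2}\le CK\Big(1+\int_Gu^2|z|^{-2}dz\Big)\le CK\mathcal E .$$
By (1) and (8),
$$\int_ZV^{2+\theta}S|x|^{-2}dv_h\le C\varepsilon K\mathcal E=o(1)\mathcal E.\tag{13}$$

On $B_\rho$ we have $S\ge K(2\rho)^{-n}\int_{G\cap B_\rho}u^2$. Hence $\int_{G\cap B_\rho}u^2/S\le(2\rho)^n/K$. Summing over dyadic annuli gives $\int_{G\cap B_\rho}W\le C\rho^{n-2}/K$. For $F\subset G$ of finite positive measure, take $\rho=(K|F|)^{1/n}$ to get
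$$\int_FW\le C\rho^{n-2}/K+\rho^{-2}|F|\le CK^{-2/n}|F|^{1-2/n}.$$
By Lemma 3,
$$\int_GWu^2\,dv_h\le CK^{-2/n}\mathcal E=o(1)\mathcal E.\tag{14}$$

Insert the four pointwise bounds into (3), and use (13) and (14):
$$\int\beta|du|_h^2\,dv_h+\int_\Omega U_\lambda u^2dv_h+\int_{\mathbb R^n\setminus\Omega}u^2dv_h\le o(1)\mathcal E.\tag{15}$$
Since $\beta\ge c_0$ and $U_\lambda\ge-C$, it follows that $\mathcal E\le C$ for large $k$.

### Step 5. The contradiction

Fix $T>0$ and put $v=\min(u,T)$. We have $\int\operatorname{div}_g(v^2X)\,dv_g=0$. By (1), the part of this integral over $Z$ has absolute value at most
$$CT^2|Z|+CT\int_Z|du|\le CT^2|Z|+CT\Big(\mathcal E\int_Zm\Big)^{1/2}=o(1).$$
On $\Omega$ we may exchange $g$ and $h$ in norms and volume forms at a cost of $o(1)$. Thus
$$\int_\Omega v^2\operatorname{div}_gX\,dv_h\le\int_\Omega2u|X|_g|du|_h\,dv_h+o(1)\le\int_\Omega\big(\beta|du|_h^2+\beta^{-1}|X|_g^2u^2\big)dv_h+o(1).$$
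By (12), $\beta^{-1}\le1+\tau/c_0\le1+CW$ on $\Omega$. So (14) lets us replace $\beta^{-1}$ by $1$.

The set $F_T=G\cap\{u>T\}$ has measure at most $CT^{-2}$. Lemma 3, with the weight $1_{F_T}$ and $\alpha=|F_T|^{2/n}$, gives $\int_{F_T}u^2\le CT^{-4/n}$. Consequently
$$\int_\Omega\big(\operatorname{div}_gX-|X|_g^2\big)u^2dv_h\le\int\beta|du|_h^2\,dv_h+CT^{-4/n}+o(1).$$
Combining this with (15) and (7) gives
$$\delta=\delta\int u^2dv_h\le CT^{-4/n}+o(1).$$
Letting $k\to\infty$ and then $T\to\infty$ gives a contradiction. Theorem A is proved. ∎

## 5. Proof of Theorem B

The construction uses the Cioranescu–Murat effect for perforated domains [CM] and zero area singularities in the sense of Bray and Jauregui [BJ]. We then push the singularities out of the cube, in the spirit of Gromov's h-principle for open manifolds. The notation of §§2–4 is no longer in force.

Use coordinates $(x,z)\in\mathbb R^{n-1}\times\mathbb R$, and let $Q=(0,1)^{n-1}\times(1,2)$. Recall that $U^{4/(n-2)}g_E$ has scalar curvature $-\frac{4(n-1)}{n-2}U^{-\frac{n+2}{n-2}}\Delta U$. Thus
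$$g=e^{4z/(n-2)}g_E$$
has negative scalar curvature. Put $s=2p_n=(n-1)(1+\frac2n)$, and note that $n-1<s<n+1$.

Let $\operatorname{dis}(h)=\max(\mu_1,\mu_n^{-1})$, with eigenvalues taken relative to $g_E$. For measurable metrics, write $h_j\Rightarrow h$ if $h_j^{\pm1}\to h^{\pm1}$ in $L^{p_n}(Q)$. By Vitali's theorem, this holds if $h_j\to h$ in measure and $\operatorname{dis}(h_j)^s$ is equi-integrable.

We first construct singular metrics $h_\varepsilon\Rightarrow g$. We then approximate each $h_\varepsilon$, in the same sense, by smooth metrics of positive scalar curvature. A diagonal sequence proves the theorem.

### Step 1. A conformal factor vanishing on thin cylinders

There is a $\mathbb Z^{n-1}$-periodic function $\Gamma\ge0$, smooth off the poles $(\frac12+\mathbb Z)^{n-1}$, such that $\Delta\Gamma\ge\frac12$ off the poles and
$$\Gamma=\Gamma_0(r)+\frac{r^2}{2(n-1)}+\text{const}$$
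near each pole. Here $r$ is the distance to the pole, and $\Gamma_0$ is the fundamental solution of $-\Delta$ on $\mathbb R^{n-1}$.

To see this, take the Green function of the torus, whose Laplacian is $1$ off the poles. Near a pole it differs from the displayed expression by a harmonic function that vanishes at the pole and has cubic symmetry. That function is $O(r^4)$, so cutting it off at a small radius changes the Laplacian by less than $\frac12$. Finally, add a constant.

For $\varepsilon=1/j$ with $j$ a large integer, put $w(x)=1-4\varepsilon^2\Gamma(x/\varepsilon)$. Then $w\le1$ and $\Delta w\le-2$ off the rescaled poles, and $w\to1$ in measure as $\varepsilon\to0$. The sets $\{w\le0\}$ and $\{w\le\frac12\}$ consist of balls about these poles, of radii $a$ and $a'>a$ respectively. Near each pole $w$ is radial, increasing and concave.

Put $\sigma=\min(\frac12,w(2a))$. The explicit form of $\Gamma$ gives $aw'(a)\le C$ and:

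* for $n\ge4$, $a'/\varepsilon\le C\varepsilon^{2/(n-3)}$ and $\sigma\ge c$;
* for $n=3$, $a'/\varepsilon\le e^{-c/\varepsilon^2}$ and $\sigma\ge c\varepsilon^2$.

Let $A_\varepsilon\subset Q$ be the union of the vertical tubes of radius $3a'$ about the poles. Then
$$\sigma^{-2s}|A_\varepsilon|\to0,\qquad\sigma t\le w(a+at)\le Ct\quad(0\le t\le1).\tag{16}$$

The function $U=e^zw(x)$ satisfies $\Delta U=e^z(w+\Delta w)\le-e^z$. So $\bar g=U^{4/(n-2)}g_E$ has positive scalar curvature on $\{w>0\}$.

### Step 2. Collapsing the cylinders to lines

Fix an increasing diffeomorphism $\xi$ of $(0,\infty)$ with $\xi(t)=t^{(n-2)/(n+1)}$ near $0$ and $\xi(t)=t-1$ for $t\ge2$. In cylindrical coordinates about each axis, put
$$\Phi(r\omega,z)=\big(a(1+\xi(r/a))\omega,\ z\big)\qquad(0<r\le2a),$$
and let $\Phi$ be the identity outside these tubes. The metric $h_\varepsilon=\Phi^*\bar g$ is smooth and has positive scalar curvature off finitely many axes.

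For $t=r/a\le2$, the numbers $\mu_i$ of $h_\varepsilon$ are $(U\circ\Phi)^{2/(n-2)}$ times $\xi'(t)$, $(1+\xi(t))/t$, or $1$. By (16),
$$c\sigma^2t^{2/(n+1)}\le(U\circ\Phi)^{2/(n-2)}\le Ct^{2/(n+1)}.$$
Hence $\operatorname{dis}(h_\varepsilon)\le C\sigma^{-2}t^{-(n-1)/(n+1)}$ there. On the rest of $A_\varepsilon$ we have $\operatorname{dis}(h_\varepsilon)\le C\sigma^{-2}$. Since $s<n+1$,
$$\int_{A_\varepsilon}\operatorname{dis}(h_\varepsilon)^s\le C\sigma^{-2s}|A_\varepsilon|\to0 .$$
Outside $A_\varepsilon$ we have $h_\varepsilon=w^{4/(n-2)}g$ with $\frac12\le w\le1$. Thus $h_\varepsilon\Rightarrow g$.

### Step 3. Capping a cylinder

Now fix $\varepsilon$; constants may depend on it. We treat each axis separately, and translate it to $x=0$.

Cap the half-cylinder $\{r=a,\ z\ge0\}$ from below, obtaining a smooth hypersurface $\Sigma\cong\mathbb R^{n-1}$. Parametrize $\Sigma$ by $y\in\mathbb R^{n-1}$ so that $y=z\omega$ corresponds to $(a\omega,z)$ for $z\ge\frac12$. Let $t$ be the outward Euclidean distance from $\Sigma$. Consider a thin collar $\{|y|\le3,\ 0\le t\le t_0\}$.

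For $|y|\ge\frac12$, the function $U/t$ is smooth and positive up to $t=0$. Choose a smooth positive function $b$ on the collar that equals $U/t$ for $|y|\ge\frac23$. Choose a cutoff $\zeta(y)\ge0$ that equals $1$ for $|y|\le\frac34$ and vanishes for $|y|\ge\frac78$. Put
$$\tilde U=tb-C_2\zeta t^2 .$$
At $t=0$ we have $\Delta\tilde U=\Delta(tb)-2C_2\zeta$, which is everywhere negative if $C_2$ is large. After decreasing $t_0$, the metric $\tilde g=\tilde U^{4/(n-2)}g_E$ has positive scalar curvature for $0<t\le t_0$. It equals $\bar g$ for $|y|\ge\frac78$.

Use the coordinate $\ell=\text{const}\cdot t^{n/(n-2)}$. Since $\tilde U$ is comparable to $t$, the metric $\tilde g$ is uniformly equivalent to
$$\ell^{4/n}|dy|^2+d\ell^2.\tag{17}$$
Choose the constant so that, for $0<r\le2r_1$ with $r_1$ small and $1\le z\le2$, the map $\Phi$ reads
$$y=z\omega,\qquad\ell=r^\gamma,\qquad\text{where }\gamma=\frac n{n+1}.$$

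### Step 4. Removing the singular line

Fix a smooth nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(t)=t/2$ for $t\le1$ and $\chi(t)=1$ for $t\ge3$. For large $N$ put
$$\ell_0=e^{-Nz},\qquad r_0=N\ell_0^{1+2/n},\qquad\rho=(r^2+r_0^2)^{1/2}.$$
Define $\Psi_N$ on $\{r\le2r_1,\ 1\le z\le2\}$ by
$$y=Y\omega,\qquad Y=z\chi(r/r_0),\qquad\ell=\ell_0+\rho^\gamma .$$
This map is smooth across the axis, where $y=zx/(2r_0)$. For $r_1$ small and $N$ large, it takes values in the part $\ell>0$ of the collar, and $\rho,\ell\le1$.

Put $\Omega=\ell^{2/n}$ and $H=\Omega/\rho$. We claim that $\Psi_N$ is an immersion and that
$$\operatorname{dis}(\Psi_N^*\tilde g)\le CH,\tag{18}$$
with $C$ independent of $N$.

Since $\Omega\ge\rho^{2/(n+1)}\ge\rho^{1/2}$, we have $1\le\Omega^{-1}\le H$ and $\rho^{\gamma-1}\le H$. Also $\partial_zr_0=-(1+\frac2n)Nr_0$, and both $N\ell_0$ and $Nr_0^\gamma$ tend to $0$ uniformly. So for large $N$ the partial derivatives satisfy
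$$0\le Y_r,\,Y_z\le C/\rho,\qquad0\le\ell_r=\gamma r\rho^{\gamma-2}\le H,\qquad N\ell_0\le-\ell_z\le1 .$$

We may compute with the metric (17). The angular directions are stretched by $\Omega Y/r$, which is comparable to $H\ge1$. In the $(r,z)$-plane the differential is
$$J=\begin{pmatrix}\Omega Y_r&\Omega Y_z\\ \ell_r&\ell_z\end{pmatrix},\qquad|J|\le CH,\qquad|\det J|=\Omega\big(Y_r|\ell_z|+Y_z\ell_r\big).$$

If $r\le r_0$, then $|\det J|\ge\ell_0^{2/n}(2r_0)^{-1}N\ell_0=\frac12$. Hence $|J^{-1}|\le CH$.

If $r\ge r_0$, then $Y_z\ge\frac12$ and $\ell_r\ge c$. So $\det J\ne0$, and three entries of $J^{-1}$ are bounded by
$$\frac{\Omega Y_z}{|\det J|}\le\frac1{\ell_r}\le C,\qquad\frac{\ell_r+|\ell_z|}{|\det J|}\le\frac C\Omega\le CH .$$
The fourth entry vanishes for $r\ge3r_0$. For $r_0\le r\le3r_0$, its absolute value is
$$\frac{\Omega Y_r}{|\det J|}\le\frac1{N\ell_0}=\frac{\ell_0^{2/n}}{r_0}\le CH .$$
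This proves the claim.

Next,
$$H\le\ell_0^{2/n}\rho^{-1}+r^{-(n-1)/(n+1)}.$$
The second term does not depend on $N$, and it lies in $L^s$ of the tube because $s<n+1$. For the first term and each fixed $z$,
$$\int_{\mathbb R^{n-1}}\big(\ell_0^{2/n}\rho^{-1}\big)^sdx=C\ell_0^{2s/n}r_0^{\,n-1-s}=CN^{n-1-s}\,\ell_0^{(n-1)(1+2/n)-s}=CN^{n-1-s}.$$
This tends to $0$, since $s>n-1$. Hence the functions $\operatorname{dis}(\Psi_N^*\tilde g)^s$ are equi-integrable.

Finally, $\Psi_N\to\Phi$ smoothly away from the axis, uniformly for $1\le z\le2$. On $r_1\le r\le2r_1$, interpolate between $\Psi_N$ and $\Phi$ with a fixed cutoff in the coordinates $(y,\ell)$. For large $N$ the result is an immersion that equals $\Phi$ near $r=2r_1$. Replace $h_\varepsilon$ inside the tube by the pullback of $\tilde g$ under this immersion.

Doing this at every axis gives smooth metrics $h_{\varepsilon,N}$ on $\overline Q$ with positive scalar curvature. As $N\to\infty$, they converge to $h_\varepsilon$ almost everywhere, and $\operatorname{dis}(h_{\varepsilon,N})^s$ is equi-integrable. Thus $h_{\varepsilon,N}\Rightarrow h_\varepsilon$, which completes the proof of Theorem B. ∎

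Since $\mathcal D_{1-2/n}(h;g_E)\le\operatorname{dis}(h)^s$, the same example shows that the condition $\theta>1-\frac2n$ in Theorem A is sharp.
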